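\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Sp}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{The Gersten conjecture for $\mathbf{G}_m$ fails in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the Gersten conjecture for the cohomology of $\Gm$. For every prime $p$ and every $n\geq 3$ we construct a two-dimensional regular local ring of residue characteristic $p$, and a class of degree $n$ over its fraction field, which is unramified in codimension one but does not extend to the ring. Thus purity for the Brauer group has no analogue in any higher degree. We also show that for odd $p$ a generically trivial class in $H^2(S,\Z/p)$, with $S$ regular local, need not vanish.
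\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivations}
Let $R$ be a regular local ring with fraction field $K$, and let $G$ be one of the group schemes $\Gm$, $\mu_m$, $\Z/m$. Filtering flat cohomology by codimension of support gives, for each $n$, a complex
$$
0\to H^n(R,G)\to H^n(K,G)\to \bigoplus_{\mathrm{ht}\,\fp=1}H^{n+1}_{\fp}(R_\fp,G)\to\bigoplus_{\mathrm{ht}\,\fp=2}H^{n+2}_{\fp}(R_\fp,G)\to\cdots.
$$
The Gersten conjecture for $G$ asserts that it is exact for every $R$. Exactness at the first two terms means the following.
\begin{itemize}
\item[(I)] \emph{Injectivity.} The map $H^n(R,G)\to H^n(K,G)$ is injective.
\item[(P)] \emph{Purity.} A class in $H^n(K,G)$ which comes from $R_\fp$ for every prime $\fp$ of height one comes from $R$.
\end{itemize}
These statements are known in several situations.
\begin{enumerate}
\item For local rings of smooth varieties over a perfect field the complex is exact. This is due to Bloch--Ogus \cite{BO} when $m$ is invertible, and to Gros--Suwa \cite{GS} when $m$ is a power of the characteristic; see also \cite{CTHK}. Passing to the limit over $m$ gives (I) and (P) for $\Gm$ in degrees $n\geq 3$. Regular rings containing a field are treated in \cite{Panin, Shiho}.
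\item For $G=\Gm$ and $n\leq 2$, both (I) and (P) hold for every $R$. In degree $2$, injectivity is a theorem of Auslander--Goldman \cite{AG} and Grothendieck \cite[II, 1.8]{Brauer}. Purity was completed by \v{C}esnavi\v{c}ius \cite{Ces}, after work of Gabber.
\item In mixed characteristic there are results for rings smooth over a discrete valuation ring, going back to Gillet--Levine \cite{GL, Geisser, SS}, and for two-dimensional henselian rings with invertible coefficients \cite{Sak}.
\end{enumerate}
We show that the conjecture is false for ramified rings at the residue characteristic, and that both (P) and (I) can fail.

\subsection*{Statement of the main result}

\begin{pg}\label{P:ring}
Fix a prime $p$, an integer $n\geq 1$, and a compatible system $\zeta_{p^r}$ of primitive $p^r$-th roots of unity. Put $k=\overline{\mathbf F}_p$ and $O_0=W(k)[\zeta_{p^2}]$. Let $O$ be the completed localization of $O_0[t_1,\dots,t_{n-1}]$ at the prime $(\zeta_{p^2}-1)$. It is a discrete valuation ring with residue field $k(t_1,\dots,t_{n-1})$. With $N=2p^3$, set
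$$
g=(1+xy)^p-\zeta_{p^2}(1+x^N+y^N),\qquad R=O[[x,y]]/(g).
$$
Modulo the square of the maximal ideal, $g$ is the uniformizer $1-\zeta_{p^2}$. Hence $R$ is a complete regular local ring of dimension two with maximal ideal $(x,y)$. It is flat over $O$, since $g$ is nonzero modulo $\zeta_{p^2}-1$. We write $K$ for its fraction field, $X^\circ$ for its punctured spectrum, and $U=\Sp R[1/p]$.
\end{pg}

\begin{thm}\label{T:main}
Let $n\geq 3$. There is a class in $H^n(X^\circ,\Gm)$ whose restriction to $K$ is not in the image of $H^n(R,\Gm)$. In particular {\rm (P)} fails for $\Gm$ in degree $n$.

For all sufficiently large powers $q$ of $p$, the same is true for $\mu_q$ when $n\geq 3$, and for $\Z/q$ when $n\geq 2$.
\end{thm}

This follows from a statement about arbitrary Tate twists. For a prime $\fp$ of height one, let $K^h_\fp$ be the fraction field of the henselization of $R_\fp$.

\begin{thm}\label{T:twist}
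Let $i\neq n-1$ be an integer. There are a power $q$ of $p$ and a class $\alpha\in H^n(U,\Z/q(i))$ such that:
\begin{itemize}
\item[(i)] $\alpha$ vanishes over $K^h_\fp$ for each prime $\fp$ of height one containing $p$;
\item[(ii)] the image of $\alpha$ in $H^n(K,\Q_p/\Z_p(i))$ is nonzero.
\end{itemize}
\end{thm}

The idea is as follows. After adjoining $\zeta_{p^3}$ the ring becomes singular, and a modification of it contains an exceptional curve of positive $p$-rank. The \'etale $\Z/q$-covers of this curve give covers of the punctured spectrum which split along $p=0$. Their norms vanish, as they must by purity of the branch locus. We show that the norm no longer vanishes if one first applies a nonzero Tate twist. Cup product with the units $t_1,\dots,t_{n-1}$ then brings the class to the required degree and weight.

\subsection{Failure of injectivity}\label{S:inj}
Let $p$ be odd, and let $D$ be a discrete valuation ring of residue characteristic $p$, with uniformizer $\pi$. Let $G$ be a commutative finite flat group scheme over $D$ whose generic fiber is the quadratic twist of $\mu_p$ by $\sqrt{\pi}$. We have two examples in mind.
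\begin{itemize}
\item[(a)] $D$ is the localization of $\Z[\zeta_p+\zeta_p^{-1}]$ at the prime above $p$, with $\pi=(\zeta_p-\zeta_p^{-1})^2$ and $G=\Z/p$.
\item[(b)] $D=k[\pi]_{(\pi)}$, and $G$ is the height one group scheme $\Sp D[z]/(z^p)$ with group law $(z+z')/(1+\pi zz')$.
\end{itemize}
Consider the two-dimensional regular local ring
$$
S=\bigl(D[s,x,y]/(y^2-x^p-\pi-\pi^2s)\bigr)_{(\pi,x,y)}.
$$

\begin{thm}\label{T:inj}
There is a nonzero class $\xi\in H^2(S,G)$ which vanishes over $S[1/\pi]$. In case {\rm (a)} its image in $H^2(S,\Q_p/\Z_p)$ is nonzero, so {\rm (I)} fails for $\Z/p^r$ for every $r\geq 1$.
\end{thm}

In case (a) the ring $S$ is essentially of finite type over $\Z$. In case (b) it is a local ring of a smooth variety over $k$, so the results in (1) do not extend to nonconstant group schemes of order $p$. The next result shows that for $\Z/p$ the hypotheses of \ref{T:inj} are sharp.

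\begin{thm}\label{T:positive}
Let $A$ be a regular local ring of mixed characteristic $(0,p)$, with fraction field $M$. If the normalization of $A$ in $M(\zeta_p)$ is regular, then $H^2(A,\Z/p)\to H^2(M,\Z/p)$ is injective. This applies when $\dim A=1$, when $p=2$, and when $p\notin\mathfrak m_A^2$.
\end{thm}

\begin{rem}
The proof of \ref{T:inj} rests on the fact that the class group of a singular local ring can grow under \'etale localization. This is the mechanism behind the classical generically trivial Brauer classes on singular surfaces \cite[II, 1.11]{Brauer}, \cite{Oj}. We also recall announcements from 2026 that the $K$-theoretic Gersten conjecture fails for ramified rings. One of them, which we believe is due to N.~Feld, concerns $K_2(-;\Z/3)$ of a complete ring with a cuspidal equation much like that of $S$. We quote these from memory and do not use them.
\end{rem}

\begin{rem}
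We do not decide whether (I) holds for $\Gm$ or $\mu_q$ in degrees $n\geq 3$.
\end{rem}

\subsection*{Prerequisites}
Cohomology is flat cohomology, which is \'etale cohomology for smooth coefficients. Besides standard \'etale cohomology, the proof of \ref{T:main} uses the Deuring--Shafarevich formula and a theorem of Kato, recalled in \ref{P:Kato}.

\section{The modification $Y$ and the ring $V$}

\begin{pg}
Put $O_0'=O_0[\zeta_{p^3}]$. Let $F\subset F'$ be the fraction fields of $O_0\subset O_0'$, and let $\Delta=\mathrm{Gal}(F'/F)$, a cyclic group of order $p$. Set
$$
\lambda=\zeta_{p^3}-1,\qquad \rho=\zeta_p-1.
$$
Then $\lambda$ is a uniformizer of $O_0'$, and $p$ has valuation $p^2(p-1)$. The binomial theorem gives
\begin{equation}\label{E:cong}
\frac{\rho}{\lambda^{p^2}}\equiv 1,\qquad \frac{(1+\rho T)^p-1}{\rho^p}\equiv T^p-T \pmod{\lambda}.
\end{equation}
In the second congruence the coefficient of $T$ is found by setting $T=1$.

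Let $R_0=O_0[[x,y]]/(g)$ and $R_0'=R_0\otimes_{O_0}O_0'$. Both are complete local rings of dimension two with residue field $k$, and $R_0'/(\lambda)=R_0/(\zeta_{p^2}-1)$. The element $z=(1+xy)/\zeta_{p^3}$ of $R_0'$ satisfies
\begin{equation}\label{E:z}
z^p=1+x^N+y^N.
\end{equation}
\end{pg}

\begin{pg}[The modification $Y$]
The ideals $(x,y)$ and $(z-1,\rho)$ of $R_0'$ are both primary to the maximal ideal. For the second, note that a prime containing it contains $\lambda$, hence $xy$, and also $x^N+y^N$ by \eqref{E:z}. Thus $[x:y]$ and $[z-1:\rho]$ define a map from the punctured spectrum of $R_0'$ to $\PP^1\times\PP^1$. Let
$$
Y\subset \Sp (R_0')\times\PP^1\times\PP^1
$$
be the closure of its graph. The map $Y\to\Sp R_0'$ is proper, and it is an isomorphism over the punctured spectrum. Its closed fiber $C\subset\PP^1_k\times\PP^1_k$ is nowhere dense in $Y$, so $\dim C\leq 1$.

Write $s=x/y$ and $T=(z-1)/\rho$ for the two coordinates. An element of $\Delta$ sends $z$ to $\zeta_p^cz$ for some $c\in\Z/p$. It therefore fixes $s$ and sends $T$ to $\zeta_p^cT+(\zeta_p^c-1)/\rho$. So $\Delta$ acts on $Y$, and its action on $C$ is $(s,T)\mapsto(s,T+c)$.
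\end{pg}

\begin{pg}[The curve $E$]
Let $E$ be the smooth projective curve over $k$ with equation
$$
T^p-T=s^{p^3}+s^{-p^3}.
$$
After translating $T$ by a function of $s$, this becomes $T^p-T=s+s^{-1}$. So $E$ is a connected $\Delta$-cover of the $s$-line, totally ramified over $0$ and $\infty$ and unramified elsewhere.

Put $\kappa_0=k(E)(w)$ with $w^2=s$. The extension $\kappa_0/k(E)$ has degree prime to $p$ if $p$ is odd, and is purely inseparable if $p=2$. In both cases, for every power $q$ of $p$,
\begin{equation}\label{E:kappa}
H^1(E,\Z/q)\to H^1(\kappa_0,\Z/q)\quad\text{is injective.}
\end{equation}
\end{pg}

\begin{lem}\label{L:V}
Let $\nu$ be a square root of $\lambda$. There is a complete discrete valuation ring $V$ containing $O\otimes_{O_0}O_0'[\nu]$, with uniformizer $\nu$ and residue field $\kappa_0(t_1,\dots,t_{n-1})$, and an injective local homomorphism of $O$-algebras $R\to V$, such that $x/y$ and $(z-1)/\rho$ lie in $V$ and reduce to $s$ and $T$.
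\end{lem}

\begin{proof}
The ring $O_1=O\otimes_{O_0}O_0'[\nu]$ is a complete discrete valuation ring with uniformizer $\nu$ and the same residue field as $O$. Start from the completion of $O_1[w]_{(\nu)}$, and let $V$ be its unramified extension obtained by adjoining a root of $T^p-T=w^N+w^{-N}$ to the residue field. Then $V$ has the stated residue field.

For $\tau\in V$ put
$$
x=\nu w,\qquad y=\nu w^{-1}\bigl(1+\zeta_{p^3}\lambda^{-1}\rho\,\tau\bigr).
$$
Then $1+xy=\zeta_{p^3}(1+\rho\tau)$, so the equation $g(x,y)=0$ is equivalent to
$$
\frac{(1+\rho\tau)^p-1}{\rho^p}=\frac{\lambda^{p^3}}{\rho^p}\Bigl(w^N+w^{-N}\bigl(1+\zeta_{p^3}\lambda^{-1}\rho\,\tau\bigr)^N\Bigr).
$$
This is a polynomial equation in $\tau$ with coefficients in $V$. By \eqref{E:cong} its reduction is $\tau^p-\tau=w^N+w^{-N}$, which has $T$ as a simple root. Hensel's lemma gives a solution $\tau$ lifting $T$. Since $x$ and $y$ lie in the maximal ideal of $V$, we obtain a local homomorphism $R\to V$. Under it $(z-1)/\rho=\tau$, and $x/y$ reduces to $w^2=s$.

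The kernel is not the maximal ideal, since $x\neq 0$ in $V$. Suppose it is a prime $\mathfrak q$ of height one. A valuation ring of the fraction field of $R/\mathfrak q$ which dominates $R/\mathfrak q$ has residue field algebraic over $k(t_1,\dots,t_{n-1})$. But the reduction of $x/y$ is transcendental over this field. So the kernel is zero.
\end{proof}

\begin{pg}\label{P:EinC}
Let $L$ be the fraction field of $V$. The map $\Sp L\to\Sp R_0'$ lands in the punctured spectrum, so by properness it extends to $\Sp V\to Y$. By \ref{L:V} the closed point of $\Sp V$ goes to the generic point of the image of $E$ in $\PP^1_k\times\PP^1_k$. Hence $E$ is the normalization of an irreducible component of $C$, and the map $E\to Y$ is $\Delta$-equivariant.
\end{pg}

\section{Observations about characters}

\begin{pg}\label{P:twist}
Fix an integer $m\neq 0$ and put $q=p^{3+v_p(m)}$. The cyclotomic character maps the absolute Galois groups of $F$ and $F'$ onto $1+p^2\Z_p$ and $1+p^3\Z_p$. Its $m$-th power maps them onto $1+(q/p)\Z_p$ and $1+q\Z_p$. So $\Z/q(m)$ has a generator $e$ over $F'$, and $\Delta$ has a generator $\sigma$ with
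$$
\sigma(e)=(1+q/p)\,e.
$$
Define
$$
\Theta=\sum_{a=0}^{p-1}(1+aq/p)\,\sigma^a\in\Z[\Delta].
$$
\end{pg}

\begin{lem}\label{L:theta}
There is a class $\psi\in H^1(Y,\Z/q)$ such that $\Theta\psi$ has nonzero restriction to $E$.
\end{lem}

\begin{proof}
By proper base change $H^1(Y,\Z/q)=H^1(C,\Z/q)$. Let $f:\widetilde C\to C$ be the normalization. The map $\Z/q\to f_*\Z/q$ is injective and its cokernel has finite support, so $H^1(C,\Z/q)\to H^1(\widetilde C,\Z/q)$ is surjective. By \ref{P:EinC}, the map $H^1(Y,\Z/q)\to H^1(E,\Z/q)$ is therefore surjective, and it is $\Delta$-equivariant. It remains to show that $\Theta$ is nonzero on $H^1(E,\Z/q)$.

Let $H=H^1(E,\Z_p)$. This is a free $\Z_p$-module whose rank is the $p$-rank $\gamma$ of $E$, and $H^1(E,\Z/q)=H/qH$. For a $\Z/p$-cover of $\PP^1$ with $b$ branch points, the Deuring--Shafarevich formula \cite{Crew} reads $\gamma-1=-p+b(p-1)$. Here $b=2$, so $\gamma=p-1$.

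The operator $\sum_a\sigma^a$ factors through $H^1(\PP^1,\Z_p)=0$. So $H$ is free of rank one over $\Z_p[\zeta_p]$, with $\sigma$ acting as $\zeta_p$. Thus $\Theta$ acts on $H$ by
$$
\frac qp\sum_{a=0}^{p-1}a\,\zeta_p^a=\frac{q}{\zeta_p-1},
$$
and this element is not divisible by $q$ in $\Z_p[\zeta_p]$.
\end{proof}

\begin{lem}\label{L:split}
Let $\eta$ be a prime of height one of $R_0$ containing $p$. Every class in $H^1(Y,\Z/q)$ vanishes over $R_{0,\eta}^h\otimes_{O_0}O_0'$.
\end{lem}

\begin{proof}
The spectrum of this ring maps to the punctured spectrum of $R_0'$, and hence to $Y$. The ring is henselian local with residue field $k(\eta)$, so it suffices to prove that the class vanishes over $k(\eta)$. The normalization of $R_0/\eta$ is a complete discrete valuation ring with fraction field $k(\eta)$ and algebraically closed residue field. By properness $\Sp k(\eta)\to Y$ extends to its spectrum, which has no nontrivial \'etale covers.
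\end{proof}

\begin{prop}\label{P:phi}
There is a class $\phi\in H^1(R_0[1/p],\Z/q(m))$ such that:
\begin{itemize}
\item[(i)] $\phi$ vanishes over $R^h_{0,\eta}[1/p]$ for each prime $\eta$ of height one containing $p$;
\item[(ii)] $\phi|_L=\psi_0\otimes e$, where $\psi_0$ is an unramified character of $L$ whose reduction comes from a nonzero element of $H^1(\kappa_0,\Z/q)$.
\end{itemize}
\end{prop}

\begin{proof}
Take $\psi$ as in \ref{L:theta} and restrict it to the open subscheme $\Sp R_0'[1/p]$ of $Y$. This scheme is a Galois \'etale cover of $\Sp R_0[1/p]$ with group $\Delta$. Let $\phi$ be the corestriction of $\psi\otimes e$. Corestriction commutes with base change, so (i) follows from \ref{L:split}.

The pullback of $\phi$ to $R_0'[1/p]$ is
$$
\sum_{a=0}^{p-1}\sigma^a(\psi)\otimes\sigma^a(e)=(\Theta\psi)\otimes e.
$$
Let $\psi_0$ be the pullback of $\Theta\psi$ along $\Sp V\to Y$. Its reduction comes from $(\Theta\psi)|_{\kappa_0}$, which is nonzero by \ref{L:theta} and \eqref{E:kappa}. This proves (ii).
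\end{proof}

\section{Proof of Theorems \ref{T:twist} and \ref{T:main}}

\begin{pg}\label{P:Kato}
For a field $M$, write $H^d_{p^r}(M)$ for $H^d(M,\Z/p^r(d-1))$ if $p\neq 0$ in $M$, and for $H^1(M,W_r\Omega^{d-1}_{\log})$ otherwise. A character $\chi\in H^1(M,\Z/p^r)$ and elements $a_1,\dots,a_{d-1}\in M^*$ define a class $\{\chi,a_1,\dots,a_{d-1}\}$ in $H^d_{p^r}(M)$.

Suppose that $M$ is a complete discretely valued field, of either characteristic, with uniformizer $\varpi$ and residue field $\kappa$ of characteristic $p$. Kato \cite[Theorem 3]{Kato} shows that lifting characters to unramified characters, and elements of $\kappa^*$ to units, defines maps $\ell:H^d_{p^r}(\kappa)\to H^d_{p^r}(M)$, and that
$$
H^d_{p^r}(\kappa)\oplus H^{d-1}_{p^r}(\kappa)\to H^d_{p^r}(M),\qquad(\beta,\beta')\mapsto \ell(\beta)+\{\ell(\beta'),\varpi\},
$$
is injective.
\end{pg}

\begin{lem}\label{L:nonzero}
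Let $M$ be a complete discretely valued field with residue field $\kappa_0(t_1,\dots,t_{n-1})$, and choose lifts of the $t_a$ to $M$. Let $\chi\in H^1(M,\Z/p^r)$ be the unramified lift of a nonzero character of $\kappa_0$. Then $\{\chi,t_1,\dots,t_{n-1}\}\neq 0$.
\end{lem}

\begin{proof}
By injectivity on the first summand in \ref{P:Kato}, it suffices to show that the corresponding class over the residue field is nonzero. It is nonzero even over $\kappa_0((t_1))\cdots((t_{n-1}))$, by injectivity on the second summand applied $n-1$ times.
\end{proof}

\begin{proof}[Proof of \ref{T:twist}]
Apply \ref{P:phi} with $m=i-n+1$. The $t_a$ are units of $R$, so they have Kummer classes $(t_a)\in H^1(U,\Z/q(1))$. Put
$$
\alpha=\phi|_U\cup(t_1)\cup\dots\cup(t_{n-1})\in H^n(U,\Z/q(i)).
$$

Let $\fp\subset R$ be a prime of height one containing $p$. Its contraction $\eta$ to $R_0$ contains $p$ and does not contain $(x,y)$, so it has height one. Then $R^h_{0,\eta}[1/p]$ maps to $K^h_\fp$, and (i) follows from \ref{P:phi} (i).

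For (ii) we must show that, for every $p^r\geq q$, the image of $\alpha$ in $H^n(K,\Z/p^r(i))$ is nonzero. By \ref{L:V} the field $K$ embeds in $L$, so we may pull back to $M=L(\zeta_{p^r})$.

The field $M$ has the same residue field as $L$. Indeed $k$ is algebraically closed, so $F'(\nu,\zeta_{p^r})$ is defined over $F'(\nu)$ by an Eisenstein polynomial. This polynomial is still Eisenstein over $V$, because $\nu$ is a uniformizer of $V$.

Let $\iota$ denote the maps induced by $\Z/q\hookrightarrow\Z/p^r$. We have $\iota(\alpha)=\iota(\phi)\cup(t_1)\cup\dots\cup(t_{n-1})$, where the Kummer classes are now taken modulo $p^r$. Over $M$ we can trivialize $\Z/p^r(m)$ compatibly with $e$. This identifies $\Z/p^r(i)$ with $\Z/p^r(n-1)$, and by \ref{P:phi} (ii) it identifies $\iota(\alpha)|_M$ with $\{\iota(\psi_0),t_1,\dots,t_{n-1}\}$. Since $\iota$ is injective on characters, this class is nonzero by \ref{L:nonzero}.
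\end{proof}

\begin{proof}[Proof of \ref{T:main}]
Let $j:U\hookrightarrow X^\circ$ be the inclusion. Its complement is the finite set of height one primes $\fp$ containing $p$. By excision, the boundary map
$$
H^n(U,\Z/q(i))\to H^{n+1}_\fp(X^\circ,j_!\Z/q(i))
$$
factors through $H^n(K^h_\fp,\Z/q(i))$. So by \ref{T:twist} (i) the class $\alpha$ extends to a class $\tilde\alpha\in H^n_{\text{\'et}}(X^\circ,j_!\Z/q(i))$.

Take $i=1$ and $n\geq 3$, so that $i\neq n-1$. Let $\beta\in H^n(X^\circ,\Gm)$ be the image of $\tilde\alpha$ under $j_!\mu_q\to\mu_q\to\Gm$. The group $H^{n-1}(K,\Gm)$ is torsion, so by the Kummer sequences the map $H^n(K,\Q_p/\Z_p(1))\to H^n(K,\Gm)$ is injective. By \ref{T:twist} (ii), the class $\beta|_K$ is therefore nonzero, and it has $p$-power order.

On the other hand $R$ is henselian. If $\kappa$ is its residue field, then $H^n(R,\Gm)=H^n(\kappa,\Gm)$ by \cite[III, 11.7]{Brauer}. Over $\kappa$ we have an exact sequence of \'etale sheaves
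$$
0\to\Gm\xrightarrow{\ p\ }\Gm\to\Gm/p\to 0.
$$
The group $H^{n-1}(\kappa,\Gm/p)$ vanishes, because $n-1\geq 2$ and $\kappa$ has $p$-cohomological dimension at most one. So $H^n(R,\Gm)$ is a torsion group with no element of order $p$, and its image cannot contain $\beta|_K$.

For each $p^r\geq q$ the class $\beta$ comes from a class in $H^n(X^\circ,\mu_{p^r})$. The restriction of that class to $K$ cannot come from $R$ either.

Finally take $i=0$ and $n\geq 2$. The image of $\tilde\alpha$ in $H^n(X^\circ,\Z/p^r)$ is nonzero over $K$, whereas $H^n(R,\Z/p^r)=H^n(\kappa,\Z/p^r)=0$.
\end{proof}

\section{The injectivity result}

In this section we prove \ref{T:inj}. We use the notation of \ref{S:inj}.

\begin{pg}
Put $D'=D[u]$ with $u^2=\pi$, and let $\sigma$ now denote the involution $u\mapsto-u$. By hypothesis there is an isomorphism $\theta:G\to\mu_p$ over $D'[1/\pi]$ whose $\sigma$-conjugate is $\theta$ followed by inversion. In case (a) it is $1\mapsto\zeta_p$, and in case (b) it is $z\mapsto(1+uz)/(1-uz)$. The Cartier dual of $G$ is finite over $D$, so $\theta$ extends to a homomorphism $G_{D'}\to\Gm$.

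Let $S_1$ be the localization of $S[v]/(v^2-1-\pi s)$ at the maximal ideal $(x,y,v-1)$. It is a filtered colimit of \'etale $S$-algebras whose reduction modulo $\pi$ is $S/\pi$. If $Z$ denotes the locus $\pi=0$, excision gives
\begin{equation}\label{E:excision}
H^2_Z(S,G)\simeq H^2_Z(S_1,G).
\end{equation}
\end{pg}

\begin{pg}[The class $\xi$]
In $S_1\otimes_DD'$ put $a=y-uv$ and $b=y+uv$. Then $ab=x^p$ and $b-a=2uv$. After inverting $\pi$, the elements $a$ and $b$ generate the unit ideal. There the ideals $I=(a,x)$ and $\sigma(I)=(b,x)$ are invertible and satisfy
$$
I^p=(a),\qquad I\cdot\sigma(I)=(x),
$$
as one checks on the two open sets where $a$ or $b$ is a unit.

The pair $(I,a)$ defines a class $\tau\in H^1((S_1\otimes_DD')[1/\pi],\mu_p)$, normalized so that its image in the Picard group is $[I]$. The class $\tau+\sigma(\tau)$ is given by the pair $((x),x^p)$, so it is zero. Hence $\theta^{-1}(\tau)$ is $\sigma$-invariant. Since $p$ is odd, it descends to a class
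$$
\chi\in H^1(S_1[1/\pi],G).
$$
Let $\xi\in H^2(S,G)$ be the image of its boundary $\partial\chi\in H^2_Z(S_1,G)$, using \eqref{E:excision}. By construction $\xi$ vanishes over $S[1/\pi]$.
\end{pg}

\begin{lem}\label{L:pic}
Let $D''$ be a discrete valuation ring which is finite and flat over $D'$ and has the same residue field. Then:
\begin{itemize}
\item[(i)] $\Pic((S\otimes_DD'')[1/\pi])=0$;
\item[(ii)] the ideal $I$ does not become principal in $(S_1\otimes_DD'')[1/\pi]$.
\end{itemize}
\end{lem}

\begin{proof}
Once $\pi$ is inverted, the equation of $S$ can be solved for $s$. So the ring in (i) is a localization of the polynomial ring $D''[1/\pi][x,y]$, and it is factorial.

For (ii), let $\varpi$ be a uniformizer of $D''$ and put $B=S_1\otimes_DD''$. This is the quotient of a three-dimensional regular local ring, with parameters $\varpi,x,y$, by the element $y^2-x^p-u^2v^2$. That element lies in the square of the maximal ideal. Hence the maximal ideal $(\varpi,x,a)$ of $B$ needs three generators.

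The ring $B/\varpi=S/\pi$ is a domain, because $y^2-x^p$ is irreducible for odd $p$. So $B$ is a domain in which $\varpi$ is a prime element. Also $B/(a,x)$ is a discrete valuation ring with uniformizer $\varpi$.

Suppose that $IB[1/\varpi]$ is generated by an element $h$. We may take $h\in B$ not divisible by $\varpi$. Since $B/IB$ has no $\varpi$-torsion, $h\in IB$. Since $\varpi$ is prime and does not divide $h$, the ring $B/hB$ has no $\varpi$-torsion either, and so $IB=hB$. Then the maximal ideal of $B$ is $(\varpi,h)$, a contradiction.
\end{proof}

\begin{proof}[Proof of \ref{T:inj}]
Suppose that $\xi=0$. Then $\partial\chi=\partial\chi_0$ for some $\chi_0\in H^1(S[1/\pi],G)$. Hence $\chi=\chi_0+\chi_1$ over $S_1[1/\pi]$, with $\chi_1\in H^1(S_1,G)$. Extend scalars to $D'$ and apply $\theta:G_{D'}\to\Gm$. The class $\chi_0$ goes to zero by \ref{L:pic} (i), and $\chi_1$ goes to zero because $S_1\otimes_DD'$ is local. But $\chi$ goes to $[I]$, which is nonzero by \ref{L:pic} (ii). So $\xi\neq 0$.

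In case (a), let $r\geq 1$. Repeat the argument with the images of $\chi$ and $\xi$ under $\Z/p\hookrightarrow\Z/p^r$, with $D''=D[\zeta_{p^r}]$, and with the homomorphism $\Z/p^r\to\Gm$ over $D''$ given by $1\mapsto\zeta_{p^r}$. This homomorphism extends $\theta$, so the image of $\chi$ again goes to $[I]$. Thus $\xi$ is nonzero in $H^2(S,\Z/p^r)$ for every $r$, and therefore also in the colimit.
\end{proof}

\section{The case of a regular cyclotomic extension}

\begin{proof}[Proof of \ref{T:positive}]
Let $A'$ be the normalization of $A$ in $M(\zeta_p)$. It is finite over $A$, of degree dividing $p-1$, and it is flat because both rings are regular. By the trace map \cite[XVII, 6.2.3]{SGA4}, the map $H^2(A,\Z/p)\to H^2(A',\Z/p)$ is injective. So we may replace $A$ by $A'$, which is a regular semilocal domain containing $\zeta_p$.

Let $j:\Sp A[1/p]\hookrightarrow\Sp A$ be the inclusion. For $c=2,3$ let $\mathcal U_c\subset\Gm$ be the \'etale sheaf of units congruent to $1$ modulo $p^c$. The sequence
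$$
0\to j_!\mu_p\to\mathcal U_2\xrightarrow{\ p\ }\mathcal U_3\to 0
$$
is exact. Over $A[1/p]$ it is the Kummer sequence. At a point of characteristic $p$ the second map is bijective on stalks by Hensel's lemma, since $(1+p^2T)^p=1+p^3(T+pQ(T))$ with $Q\in\Z[T]$.

The rings $A$ and $A/p^c$ are semilocal. So their Picard groups vanish, and $A^*\to(A/p^c)^*$ is surjective. It follows that $H^1(A,\mathcal U_3)=0$ and that $H^2(A,\mathcal U_2)\to H^2(A,\Gm)$ is injective. We obtain injections
$$
H^2_{\text{\'et}}(A,j_!\mu_p)\hookrightarrow H^2(A,\Gm)\hookrightarrow H^2(M,\Gm),
$$
the second by \cite[II, 1.8]{Brauer}. Identifying $\mu_p$ with $\Z/p$ over $A[1/p]$, we conclude that $H^2_{\text{\'et}}(A,j_!\Z/p)\to H^2(M,\Z/p)$ is injective. The source of this map surjects onto $H^2(A,\Z/p)$, because $H^2(A/p,\Z/p)=0$ by the Artin--Schreier sequence. This proves the first assertion.

The normalization is regular if $\dim A=1$, and it equals $A$ if $p=2$. If $p\notin\mathfrak m_A^2$, then $\zeta_p-1$ satisfies an Eisenstein equation over $A$, so $A[\zeta_p]$ is regular.
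\end{proof}

\begin{rem}
At the prime $2$, injectivity fails for a simpler reason once the coefficients are enlarged, namely Wang's counterexample \cite{Wang}. Let $A$ be the local ring of $M=\Q(\sqrt3)$ at the place $v$ above $2$. The number $16$ is an eighth power at every place except $v$, and $v(16)=8$. By reciprocity, the characters $M_v^*\to\Z/8$ which are global or unramified all vanish on $16$, while some character of $M_v^*$ does not. So $H^1(M,\Z/8)\to H^2_v(A,\Z/8)$ is not surjective, and (I) fails for $\Z/8$ in degree $2$. By \ref{T:positive} there is no one-dimensional example of this kind with coefficients $\Z/p$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{SGA4} M. Artin, A. Grothendieck, and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{AG} M. Auslander and O. Goldman, \emph{The Brauer group of a commutative ring}, Trans. Amer. Math. Soc. \textbf{97} (1960), 367--409.

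\bibitem{BO} S. Bloch and A. Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 181--201.

\bibitem{Ces} K. \v{C}esnavi\v{c}ius, \emph{Purity for the Brauer group}, Duke Math. J. \textbf{168} (2019), 1461--1486.

\bibitem{CTHK} J.-L. Colliot-Th\'el\`ene, R. Hoobler, and B. Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Algebraic $K$-theory (Toronto, 1996), Fields Inst. Commun. 16, Amer. Math. Soc., 1997, 31--94.

\bibitem{Crew} R. Crew, \emph{\'Etale $p$-covers in characteristic $p$}, Compositio Math. \textbf{52} (1984), 31--45.

\bibitem{Geisser} T. Geisser, \emph{Motivic cohomology over Dedekind rings}, Math. Z. \textbf{248} (2004), 773--794.

\bibitem{GL} H. Gillet and M. Levine, \emph{The relative form of Gersten's conjecture over a discrete valuation ring: the smooth case}, J. Pure Appl. Algebra \textbf{46} (1987), 59--71.

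\bibitem{GS} M. Gros and N. Suwa, \emph{La conjecture de Gersten pour les faisceaux de Hodge--Witt logarithmique}, Duke Math. J. \textbf{57} (1988), 615--628.

\bibitem{Brauer} A. Grothendieck, \emph{Le groupe de Brauer II, III}, Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem{Kato} K. Kato, \emph{Galois cohomology of complete discrete valuation fields}, Algebraic $K$-theory, Part II (Oberwolfach, 1980), Lecture Notes in Math. 967, Springer, 1982, 215--238.

\bibitem{Oj} M. Ojanguren, \emph{A non-trivial locally trivial algebra}, J. Algebra \textbf{29} (1974), 510--512.

\bibitem{Panin} I. Panin, \emph{The equicharacteristic case of the Gersten conjecture}, Proc. Steklov Inst. Math. \textbf{241} (2003), 154--163.

\bibitem{Sak} M. Sakagaito, \emph{A note on Gersten's conjecture for \'etale cohomology over two-dimensional henselian regular local rings}, C. R. Math. Acad. Sci. Paris \textbf{358} (2020), 33--39.

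\bibitem{SS} J. Schmidt and F. Strunk, \emph{A Bloch--Ogus theorem for henselian local rings in mixed characteristic}, Math. Z. \textbf{303} (2023).

\bibitem{Shiho} A. Shiho, \emph{On logarithmic Hodge--Witt cohomology of regular schemes}, J. Math. Sci. Univ. Tokyo \textbf{14} (2007), 567--635.

\bibitem{Wang} S. Wang, \emph{A counter-example to Grunwald's theorem}, Ann. of Math. (2) \textbf{49} (1948), 1008--1009.

\end{thebibliography}

\end{document}
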